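\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thmA}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\K{\mathbb K}\def\R{\mathbb R}\def\C{\mathbb C}\def\HH{\mathbb H}
\def\F{\mathbb F}\def\E{\mathbb E}\def\m{\mathbf m}\def\eps{\varepsilon}
\def\cR{\mathcal R}\def\cC{\mathcal C}\def\cS{\mathcal S}
\def\cB{\mathcal B}\def\cJ{\mathcal J}\def\cG{\mathcal G}
\def\Cos{\operatorname{Cos}}\def\Sin{\operatorname{Sin}}
\def\Re{\operatorname{Re}}\def\vol{\operatorname{vol}}
\def\adj{\operatorname{adj}}\def\dist{\operatorname{dist}}
\def\detR{\operatorname{det}_{\R}}
\def\ang#1{\langle #1\rangle}

\begin{document}
\title[Exact images and sharp norms]{Exact images and sharp norms of the Radon, cosine and sine transforms on Grassmannian manifolds}
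\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G_{n,r}$ be the Grassmannian manifold of $r$-dimensional subspaces of $\K^n$, $\K=\R,\C,\HH$. Genkai Zhang determined the $L^2$-closures of the images of the transforms with kernels $|\Cos|^{2\nu}$ and $|\Sin|^{2\nu}$, $\nu>0$. We determine the images themselves, for every Sobolev space and every complex $\nu$, and then study the images of the $L^p$ spaces. In all ranks we prove a sharp Hardy--Littlewood--Sobolev inequality for $-\min(\dim_\R\K,2)<2\nu<0$ and its reverse for all $\nu>0$. For the Radon transform between two Grassmannians we find all $(p,q)$ for which $L^p$ is mapped into $L^q$ and show that the norm is then one, as conjectured by Rubin. The main tool for the cosine and sine transforms is a new rearrangement inequality for real and complex linear forms.
\end{abstract}
\maketitle

\section{Introduction}

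Let $\K=\R,\C,\HH$, let $a=\dim_\R\K$, and let $G_{n,r}$, $1\le r\le n-1$, be the Grassmannian manifold of $r$-dimensional subspaces of $\K^n$. Compact homogeneous spaces carry their invariant probability measures. For $\xi\in G_{n,r}$ and $\eta\in G_{n,r'}$ let $|\Cos(\xi,\eta)|$ be the product of the cosines of the principal angles, and let $|\Sin(\xi,\eta)|=|\Cos(\xi,\eta^\perp)|$. The Radon transform (for $r\le r'$) and the cosine and sine transforms are
\begin{gather*}
\cR_{r',r}f(\eta)=\int_{\xi\subset\eta}f(\xi)\,d_\eta\xi,\qquad
\cC^{(\nu)}_{r',r}f(\eta)=\frac1{N_\nu}\int_{G_{n,r}}|\Cos(\xi,\eta)|^{2\nu}f(\xi)\,d\xi,\\
\cS^{(\nu)}_{r',r}f(\eta)=\cC^{(\nu)}_{n-r',r}f(\eta^\perp).
\end{gather*}
The constant $N_\nu$ is chosen so that $1$ is mapped to $1$. The last two transforms are meromorphic in $\nu$, and at a pole we take the leading Laurent coefficient.

Under $G=U(n,\K)$ the space $L^2(G_{n,r})$ is the sum of inequivalent irreducible subspaces $V^\m$ of highest weight $2\m$, where $\m$ runs over the partitions with at most $\min(r,n-r)$ parts. Extending work of Alesker and Bernstein \cite{AB}, Zhang \cite[Theorem 5.4]{Z} described, for $\nu>0$, which $V^\m$ lie in the closures of the images of the cosine and sine transforms. This leaves open which functions are actually in the image, and how large the image of a given function can be. We address both questions.

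With $(z)_m=z(z+1)\cdots(z+m-1)$, put
\[
[z]_\m=\prod_i\big(z-\tfrac a2(i-1)\big)_{m_i},\qquad
c_\m(\nu)=(-1)^{|\m|}\frac{[-\nu]_\m}{[\nu+\frac{an}2]_\m}.
\]
Let $\kappa=\min(r,r',n-r,n-r')$. Among the partitions with at most $\kappa$ parts, let $L_\nu$ consist of those for which $c_\m$ has the least order at $\nu$. For $\Re\nu>-a/2$ this means that $m_i\le\nu+\frac a2(i-1)$ whenever the right side is a nonnegative integer, which is the condition in \cite{Z}.

\begin{thmA}
Let $\nu\in\C$ and $s\in\R$. Put $\gamma=2\Re\nu+\frac a2(n+|r-r'|)$ for $\cC^{(\nu)}_{r',r}$, and $\gamma=2\Re\nu+\frac a2(n+|n-r-r'|)$ for $\cS^{(\nu)}_{r',r}$. The image of the Sobolev space $H^s(G_{n,r})$ consists exactly of the distributions $h=\sum_{\m\in L_\nu}h_\m$, $h_\m\in V^\m$, with
\[
\sum_{\m\in L_\nu}(1+m_1)^{2s}\prod_{i=1}^\kappa(1+m_i)^{2\gamma}\,\|h_\m\|_2^2<\infty .
\]
The image of $C^\infty(G_{n,r})$ consists of all smooth $h=\sum_{\m\in L_\nu}h_\m$.
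\end{thmA}

This follows quickly from known eigenvalue formulas; for $r=r'$ and complex $\nu$ compare \cite{OP,AGS,CO}. Our main results concern the $L^p$ spaces, where eigenvalues do not suffice. Let $SL=\{g\in GL(n,\K):|\detR g|=1\}$, and let $\delta_g(\xi)$ be the factor by which $g$ multiplies real volume on $\xi$. We write $\|f\|_p=(\int|f|^p)^{1/p}$ for all $p\ne0$.

\begin{thmA}
Let $b=\min(a,2)$, let $\nu\neq0$ be real with $2\nu>-b$, and put
\begin{equation}\label{pq}
\frac1p=1+\frac{2\nu}{an},\qquad \frac1q=-\frac{2\nu}{an}.
\end{equation}
Let $\mathcal T$ be $\cC^{(\nu)}_{r',r}$ or $\cS^{(\nu)}_{r',r}$, with any $r,r'$.
\begin{enumerate}
\item If $\nu<0$, then $\mathcal T$ maps $L^p$ into $L^q$ and $\|\mathcal Tf\|_q\le\|f\|_p$.
\item If $\nu>0$, then $\|\mathcal Tf\|_q\ge\|f\|_p$ for all $f\ge0$.
\item For $\cC^{(\nu)}_{r,r}$ and $\cS^{(\nu)}_{n-r,r}$, equality with $\|f\|_p<\infty$ holds exactly for the multiples of the functions $\delta_g^{-n/p}$, $g\in SL$. For these transforms neither exponent can be improved, even at the cost of a constant.
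\end{enumerate}
\end{thmA}

For $\K=\R,\C$ this covers every real $\nu\ne0$ for which the kernel of $\cC^{(\nu)}_{r,r}$ is integrable. The earlier results known to us are in rank one. For $n=2$, part (1) is Lieb's inequality \cite{Li} on $S^a$. For $\K=\R$ and $r=r'=1$, the theorem is the Lutwak--Zhang inequality \cite{LZ} if $2\nu\ge1$. Adamczak, Paouris, Pivovarov and Simanjuntak \cite{APPS} proved the inequality in that setting for $0<2\nu<1$, and for $-1<2\nu<0$ when $q$ is an integer. Thus already in rank one, Theorem 2 removes the integrality condition from the $L_p$ Busemann intersection inequality for star bodies.

\begin{thmA}
Let $1\le j<k\le n-1$ and $1\le p,q\le\infty$. The transform $\cR_{k,j}$ maps $L^p(G_{n,j})$ into $L^q(G_{n,k})$ if and only if
\begin{equation}\label{region}
\frac jp\le\frac kq,\qquad (n-k)\Big(1-\frac1q\Big)\le(n-j)\Big(1-\frac1p\Big),
\end{equation}
and its norm is then $1$. In particular
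\begin{equation}\label{rubin}
\|\cR_{k,j}f\|_{n/j}\le\|f\|_{n/k},
\end{equation}
with equality exactly for the multiples of the functions $\delta_g^{-k}$, $g\in SL$.
\end{thmA}

For $\K=\R$, \eqref{rubin} is the compact form of the inequality conjectured by Rubin \cite[Conjecture 2.4 and \S3]{Ru}. It was stated with an unspecified constant by Drury \cite{Dru}. The real case $j=1$ is due to Christ, Drouot and Flock \cite{Ch,Dro,Fl}.

Theorem 2 rests on Theorem \ref{rearr}, which extends the Rogers--Brascamp--Lieb--Luttinger inequality \cite{BLL} to integrands that are not products and to complex linear forms. Its proof adapts three ideas from other settings: the sliding Gaussians of \cite{BCT}, the two added dimensions of \cite{BC}, and the deformation by the torsion function of \cite{GPSY}. The coordinates in Section 5 are close to those of Milman and Yehudayoff \cite{MY}. Theorem 3 is proved by a second variation, in the spirit of Frank and Lieb \cite{FL} and of the subcritical approach of Hang and Yang \cite{HY}. Projective variations for the Funk transform also appear in \cite{IG}. The compactness we need there comes from a theorem of Gressman \cite{Gre}.

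We do not settle everything. For $\K=\HH$ the kernel of $\cC^{(\nu)}_{r,r}$ is also integrable for $-2<\nu\le-1$, and part (1) extends to $\nu=-1$ by continuity. For $-2<\nu<-1$ we prove that $L^p$ is mapped into $L^q$ (Proposition \ref{bounded}), but we obtain the best constant only in rank one (Proposition \ref{quat}). Also, the exponents in Theorem 2 are claimed to be optimal only for the transforms in part (3).

\section{Grassmannian manifolds and the three transforms}

\subsection{Factorization and diagonalization}
We quote two eigenvalue formulas. By \cite[Proposition 5.1]{Z} and \cite{OP}, the transform $\cC^{(\nu)}_{r,r}$ acts on $V^\m$ as $c_\m(\nu)$, and its normalizing constant is
\begin{equation}\label{Nnu}
N_\nu=\mathrm{const}\cdot\prod_{i=1}^r\frac{\Gamma(\nu+\frac a2i)}{\Gamma(\nu+\frac a2(n-r+i))}.
\end{equation}
By \cite{Gri} (see also \cite{SZ}), for $j\le k$,
\begin{equation}\label{RR}
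\cR_{k,j}^*\cR_{k,j}=\frac{[\frac a2j]_\m\,[\frac a2(n-k)]_\m}{[\frac a2k]_\m\,[\frac a2(n-j)]_\m}\quad\text{on }V^\m\subset L^2(G_{n,j}).
\end{equation}

Let $P_\eta$ be the orthogonal projection onto $\eta$. For $\xi,\xi_1\in G_{n,j}$ with $\xi_1\subset\eta$ and $\xi$ generic, we have $|\Cos(\xi,\xi_1)|=|\Cos(\xi,\eta)|\,|\Cos(P_\eta\xi,\xi_1)|$. Integrating over $\xi_1$ gives
\begin{equation}\label{factor}
\cC^{(\nu)}_{k,j}=\cR_{k,j}\,\cC^{(\nu)}_{j,j},\qquad j\le k.
\end{equation}
Since $|\Cos(\xi,\eta)|=|\Cos(\xi^\perp,\eta^\perp)|$, every cosine or sine transform takes this form after passing to orthogonal complements.

\subsection{The action of $SL$}
We have $\delta_{gg'}(\xi)=\delta_g(g'\xi)\delta_{g'}(\xi)$. The Jacobian of $\xi\mapsto g\xi$ is $\delta_g(\xi)^{-n}$, as one sees on the tangent space $\operatorname{Hom}(\xi,\K^n/\xi)$. Hence
\[
\pi_p(g)f(\xi)=\delta_g(\xi)^{-n/p}f(g\xi)
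\]
preserves $\|f\|_p$. In the same way, the Jacobian of $g$ on the manifold of flags $\xi\subset\eta$ of dimensions $j<k$ is $\delta_g(\xi)^{-k}\delta_g(\eta)^{j-n}$. For subspaces of complementary dimensions,
\[
|\Sin(g\xi,g\zeta)|^a\,\delta_g(\xi)\delta_g(\zeta)=|\Sin(\xi,\zeta)|^a .
\]
With $p,q$ as in \eqref{pq}, it follows that
\begin{equation}\label{inter}
\cS^{(\nu)}_{n-r,r}\pi_p(g)=\pi_q(g)\cS^{(\nu)}_{n-r,r},\qquad
\cR_{k,j}\pi_{n/k}(g)=\pi_{n/j}(g)\cR_{k,j}.
\end{equation}

\begin{lemma}\label{proper}
Let $\mu$ be an absolutely continuous probability measure on $G_{n,r}$. As $g\to\infty$ in $SL$, we have $\delta_g\to\infty$ in measure and $\int\log\delta_g\,d\mu\to\infty$. The stabilizer of $\mu$ in $SL$ is compact.
\end{lemma}
\begin{proof}
Write $g=k\operatorname{diag}(e^{s_1},\dots,e^{s_n})k'$ with $k,k'\in G$, $s_1\ge\dots\ge s_n$ and $\sum s_i=0$. Then $s_1+\dots+s_r\ge s_1/n$. Therefore
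\[
\log\delta_g(\xi)\ge as_1/n+a\log|\Cos(k'\xi,\K^r)|,\qquad \log\delta_g(\xi)\ge-an^2s_1.
\]
The set where the cosine is less than $\eps$ has $\mu$-measure tending to $0$ with $\eps$, uniformly in $k'$. This gives the two limits. On the stabilizer, $\int\log\delta_g\,d\mu$ is a homomorphism into $\R$ that is bounded below. It therefore vanishes, and the stabilizer is compact.
\end{proof}

A \emph{reflection along} a unit vector $e$ is a $\K$-linear map that fixes a hyperplane pointwise and sends $e$ to $-e$.

\begin{lemma}\label{refl}
Let $\mu$ be as in Lemma \ref{proper}. If $\mu$ is invariant under $1-2ee^*$ for almost every $e$, then $d\mu=d\xi$. If $\mu$ is invariant under some reflection along $e$ for almost every $e$, then $d\mu=\delta_g^{-n}d\xi$ for some $g\in SL$.
\end{lemma}
\begin{proof}
In the first case the stabilizer, being closed, contains all unitary reflections. It thus contains the rotations through principal angles, and is transitive on $G_{n,r}$. In the second case we conjugate the compact stabilizer into $G$ and apply the first case.
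\end{proof}

\section{Spectral symbols and range characterization}

\begin{proof}[Proof of Theorem 1]
It suffices to treat \eqref{factor}, for which $\kappa=\min(j,n-k)$. The leading Taylor coefficient of $(z)_m$ at $z_0$ is the product of the nonzero factors $z_0+u$. Its modulus is comparable to $m!\,(1+m)^{\Re z_0-1}$, uniformly in $m$.

By \eqref{RR}, $\cR_{k,j}$ kills $V^\m$ if $\m$ has more than $\kappa$ parts. Otherwise it maps $V^\m$ onto the corresponding subspace of $L^2(G_{n,k})$, multiplying norms by a factor comparable to $\prod_{i\le\kappa}(1+m_i)^{-a(k-j)/2}$.

For these $\m$ the poles of $c_\m$ lie in a fixed discrete set and have order at most $\kappa$. Off this set $c_\m$ grows polynomially in $\m$, locally uniformly. This gives the meromorphic continuation. Its leading coefficient at $\nu$ is nonzero on $V^\m$ exactly when $\m\in L_\nu$. The leading coefficient of $c_\m$ has modulus comparable to $\prod_{i\le\kappa}(1+m_i)^{-2\Re\nu-an/2}$. So for $\m\in L_\nu$ the transform multiplies norms on $V^\m$ by a factor comparable to $\prod_{i\le\kappa}(1+m_i)^{-\gamma}$.

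The eigenvalue of $1-\Delta$ on $V^\m$ is comparable to $(1+m_1)^2$, and both assertions follow.
\end{proof}

The next bound follows from the interpolation argument of Kunze and Stein. We need it to produce maximizers.

\begin{proposition}\label{bounded}
For $-an/4\le\nu<0$ and $p,q$ as in \eqref{pq}, the transform $\cC^{(\nu)}_{r,r}$ is bounded from $L^p$ to $L^q$.
\end{proposition}
\begin{proof}
Each factor of $c_\m(z)$ has the form $(z-c)/(z+\frac{an}2+c)$ with $c>-an/4$. Hence $\cC^{(z)}_{r,r}$ is a holomorphic family of contractions of $L^2$ for $\Re z\ge-an/4$. For $\Re z=0$ it maps $L^1$ to $L^\infty$ with norm $1/|N_z|$, which grows polynomially by \eqref{Nnu}. Apply Stein's interpolation theorem.
\end{proof}

\begin{lemma}\label{compact}
Let $T$ be $\cR_{k,j}$ with $j<k$, or $\cC^{(\nu)}_{r,r}$ with $\nu>-a/2$. If $T:L^p\to L^q$ is bounded and $1<p\le p_1<\infty$, $1\le q_1<q$, then $T:L^{p_1}\to L^{q_1}$ is compact.
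\end{lemma}
\begin{proof}
By the estimates above, $T$ is compact on $L^2$. It is a contraction on $L^1$ and $L^\infty$, so it is compact on $L^{p_1}$ by Krasnosel'skii's interpolation theorem. Finally, a sequence that converges in $L^{p_1}$ and is bounded in $L^q$ converges in $L^{q_1}$.
\end{proof}

\section{A rearrangement inequality for real and complex linear forms}

\subsection{The inequality for sets}
In this section $\F=\R$ or $\C$, and $b=\dim_\R\F$. For $A\subset\F$, let $A^*$ be the ball centred at $0$ with the same measure $|A|$. Let $\ell_1,\dots,\ell_N$ be nonzero $\F$-linear forms on $\F^d$, the first $d$ of which are the coordinates. Let $J(u_1,\dots,u_N)$ be a real polynomial that has degree at most one in each variable and is divisible by $u_1\cdots u_d$. For integrable $\phi_i:\F\to[0,1]$ put
\[
V(\phi)=\int_{\F^d}J\big(\phi_1(\ell_1y),\dots,\phi_N(\ell_Ny)\big)\,dy .
\]
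We identify sets with their indicator functions and write $\partial_I=\prod_{i\in I}\partial_i$.

\begin{theorem}\label{rearr}
Suppose $\partial_IJ\ge0$ on $[0,1]^N$ for every set $I$ of $d+1$ indices. Then $V(A_1,\dots,A_N)\le V(A_1^*,\dots,A_N^*)$ for all sets $A_i$ of finite measure.
\end{theorem}

The case $d=1$ is classical. Relabel so that the balls $\ell_i^{-1}A_i^*$ decrease, and let $J_i$ be the value of $J$ at $(1,\dots,1,0,\dots,0)$ with $i$ ones. Telescoping gives $J(u)\le\sum u_i(J_i-J_{i-1})$ on $\{0,1\}^N$, with equality for nonincreasing $u$. Integration proves the claim.

So let $d\ge2$. The quantity $V$ is continuous in $\phi_i\in L^1$, locally uniformly in the forms. It is therefore continuous in $\ell_{d+1},\dots,\ell_N$, and we may assume that any $d$ of the forms are independent.

Replacing $\phi_i$ by $\phi_i'$ changes $V$ by $\int(\phi_i'-\phi_i)\sigma_i^\phi$. Here $\sigma_i^\phi(z)$ is the suitably normalized integral of $(\partial_iJ)(\phi_1(\ell_1y),\dots)$ over the hyperplane $\ell_iy=z$. Each monomial of $\partial_iJ$ has at least $d-1$ factors, and any $d-1$ of the other forms are coordinates on this hyperplane. Hence $\sigma_i^\phi$ is bounded, and $\phi\mapsto\sigma^\phi_i$ is continuous from $L^1$ to the supremum norm. Approximating $\phi$ by continuous functions of compact support shows that $\sigma_i^\phi$ is continuous.

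\begin{lemma}\label{div}
Let $B_i\subset\F$ be bounded smooth open sets. Let $-\Delta T_i=1$ in $B_i$, with $T_i=0$ on $\F\setminus B_i$. Let $\varphi:\R\to[0,1]$ be smooth, nondecreasing and zero near $(-\infty,0]$, and put $\phi_i=\varphi(T_i)$. Then
\[
d\cdot V(\phi)\le\sum_i\int_\F\sigma_i^\phi\,\varphi'(T_i)|\nabla T_i|^2 .
\]
\end{lemma}
\begin{proof}
For $t\in\R^N$ put $\cJ(t)=J(\varphi(t_1),\dots,\varphi(t_N))$ and
\[
U(t)=\pi^{-d}\int_{\C^d}\cJ\big(t_1-|\ell_1w|^2,\dots,t_N-|\ell_Nw|^2\big)\,dw .
\]
The integral is over $\C^d$ for both fields. Its integrand has compact support because $u_1\cdots u_d$ divides $J$. The hypothesis on $J$ gives $\partial_IU\ge0$ for $|I|=d+1$.

Regard the $\ell_i$ as row vectors and put $A(\omega)=\sum\omega_i\ell_i^*\ell_i$. We claim that
\begin{equation}\label{detU}
\det A(\partial)\,U=\cJ .
\end{equation}
Near a given $t$, neither side changes if $\cJ$ is multiplied by a cutoff equal to $1$ on a large compact set. After that, $\cJ$ is a superposition, with Schwartz density, of exponentials $e^{\omega\cdot t}$ with $\Re\omega_i=1$. For these, $U=e^{\omega\cdot t}/\det A(\omega)$. This proves \eqref{detU}.

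Put $T(y)=(T_i(\ell_iy))_i$ and $g_i=(\nabla T_i)(\ell_iy)\in\F$. Consider the vector field
\[
X(y)=\sum_i\big(\adj A(\partial)\,\partial_iU\big)(T(y))\;\ell_i^*g_i
\]
on $\F^d$, where $\adj$ denotes the adjugate matrix. It is smooth with compact support, since $\varphi$ vanishes near $(-\infty,0]$.

For a constant Hermitian matrix $Q$ we have $\operatorname{div}(Q\ell_i^*g_i)=(\ell_iQ\ell_i^*)\Delta T_i$, because $\ell_iQ\ell_i^*$ is real. Moreover $\Delta T_i=-1$ wherever the $i$th term of $X$ is nonzero. So $\operatorname{div}X(y)$ is the value at $T(y)$ of a differential operator applied to $U$, with symbol
\[
-\sum_i\omega_i\,\ell_i(\adj A)\ell_i^*+v^*(\adj A)v,\qquad v=\sum_i\omega_i\ell_i^*g_i .
\]
The first term is $-d\det A$. To compute the second, consider $\sum\omega_i(\ell_i,g_i)^*(\ell_i,g_i)$, which is $A$ bordered by $v$ and $\sum\omega_i|g_i|^2$. Expanding its determinant along the border, and also by the Cauchy--Binet formula, gives
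\[
v^*(\adj A)v=\det A\sum_i\omega_i|g_i|^2-\sum_{|I|=d+1}\big|\det(\ell_i,g_i)_{i\in I}\big|^2\prod_{i\in I}\omega_i .
\]
By \eqref{detU} and $\partial_IU\ge0$ we obtain
\[
\operatorname{div}X\le-d\,\cJ(T)+\sum_i|g_i|^2(\partial_i\cJ)(T).
\]
Integrating over $\F^d$ proves the lemma.
\end{proof}

Put $M(B)=\int_B|z|^2dz$.

\begin{lemma}\label{static}
Let $B_i\subset\F$ be measurable, with $|B_i|>0$ and $M(B_i)<\infty$. Let $Z_i$ be the support of Lebesgue measure restricted to $\F\setminus B_i$. For every $\eps>0$,
\[
d\cdot V(B)-\eps\sum_i\Big(M(B_i)+\frac2bM(B_i^*)\Big)\le\sum_i|B_i|\sup_{z\in Z_i}\big(\sigma_i^B(z)-\eps|z|^2\big).
\]
\end{lemma}
\begin{proof}
First let the $B_i$ be bounded, smooth and open. In Lemma \ref{div} take $\varphi=1$ on $[\tau,\infty)$ and let $\tau\to0$. Then $\sigma_i^\phi\to\sigma_i^B$ uniformly, and the supports of the measures $d\mu_i=\varphi'(T_i)|\nabla T_i|^2dz$ approach $\partial B_i$. For smooth $\psi$,
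\[
\int\psi\,d\mu_i=\int\varphi(T_i)(\psi-\nabla\psi\cdot\nabla T_i)\longrightarrow\int_{B_i}(\psi+T_i\Delta\psi).
\]
So the mass of $\mu_i$ tends to $|B_i|$, and its second moment tends to $M(B_i)+2b\int T_i$. By the Saint-Venant inequality, $\int T_i$ is at most its value for the ball $B_i^*$; explicitly, $2b\int T_i\le\frac2bM(B_i^*)$. This proves the inequality with $\partial B_i$ in place of $Z_i$.

In general let $S_i$ be the supremum in the statement, and let $\tau>0$. The set $\{\sigma_i^B-\eps|z|^2\ge S_i+\tau\}$ is compact. It lies in the open set $\F\setminus Z_i$, which is contained in $B_i$ up to a null set. We can thus approximate $B_i$ in $L^1((1+|z|^2)dz)$ by bounded smooth open sets $B_i'$ containing this compact set. On $\partial B_i'$ we have $\sigma_i^{B'}-\eps|z|^2\le S_i+\tau+o(1)$. Apply the smooth case and pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rearr}]
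By continuity we may assume that the $A_i$ are bounded and of positive measure. Consider all tuples $B$ with $|B_i|=t|A_i|$ for a common $t=t(B)\ge1$. They form a complete metric space with distance $\sum|B_i\triangle B_i'|$. For fixed $\eps>0$ put
\[
\Phi(B)=t^{-d}V(B)-\eps\,t^{-1-2/b}\sum_iM(B_i).
\]
This function is upper semicontinuous, bounded above and invariant under dilations.

Given $\eta>0$, choose a tuple with $t=1$ at which $\Phi>\sup\Phi-\eta$. Ekeland's variational principle \cite{Ek} gives a tuple $B$ within distance $1$ of it such that
\[
\Phi(B)>\sup\Phi-\eta,\qquad \Phi(B')\le\Phi(B)+\eta\dist(B,B')\quad\text{for all }B'.
\]
In particular $t(B)$ is bounded independently of $\eta$.

Take $z_i\in Z_i$. Add to $B_i$ a subset of its complement that has measure $\tau|B_i|$ and shrinks to $z_i$ as $\tau\to0$. To first order in $\tau$ we get
\begin{multline*}
t^{-d}\Big(\sum_i|B_i|\sigma_i^B(z_i)-d\cdot V(B)\Big)\\
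-\eps\,t^{-1-2/b}\sum_i\Big(|B_i||z_i|^2-\big(1+\tfrac2b\big)M(B_i)\Big)\le\eta\sum_i|B_i|.
\end{multline*}
Take the supremum over the $z_i$ and use Lemma \ref{static}, with $\eps t^{d-1-2/b}$ in place of $\eps$. This gives
\[
\frac{2\eps}b\,t^{-1-2/b}\sum_i\big(M(B_i)-M(B_i^*)\big)\le\eta\sum_i|B_i| .
\]
If $R$ is the radius of $B_i^*$, then $M(B_i)-M(B_i^*)=\int_{B_i\triangle B_i^*}\big||z|^2-R^2\big|\,dz$. So as $\eta\to0$ the tuples $B$, dilated to $t=1$, converge to $A^*$. Hence $\Phi(A)\le\sup\Phi=\Phi(A^*)$. Now let $\eps\to0$.
\end{proof}

\subsection{The dual inequality for marginals}
We write $\ang y=(1+|y|^2)^{1/2}$, and $\phi^*$ for the symmetric decreasing rearrangement of $\phi$. From now on, $\preceq$ means $\le$ if $q>0$ and $\ge$ if $q<0$.

\begin{corollary}\label{dual}
Let $q>d$ or $q<0$, let $\frac1p+\frac1q=1$, and let $w=\ang y^{-\beta}$ with $\beta\ge0$. Let $(\ell_\theta,\psi_\theta)$ be a measurable family over a finite measure space $(\Theta,\mu)$, where $\ell_\theta$ is a nonzero linear form on $\F^d$ and $\psi_\theta$ is a positive continuous radial function on $\F$. Assume that $\psi_\theta$ decreases to $0$ with $|z|$ if $q>0$ and increases if $q<0$, and that $\Lambda(y)=\int\psi_\theta(\ell_\theta y)\,d\mu$ is finite. For integrable $F\ge0$ let $F_\theta$ be the density of the image of $F\,dy$ under $\ell_\theta$. Then
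\[
\int_\Theta\int_\F F_\theta^*\,\psi_\theta\,dz\,d\mu\preceq\Big(\int F^pw^{1-p}\Big)^{1/p}\Big(\int\Lambda^qw\Big)^{1/q}.
\]
\end{corollary}
\begin{proof}
Let $D_u$ be the centred ball of radius $u$. According to the sign of $q$, write
\[
\psi_\theta=\int1_{D_u}\,dm_\theta(u)\qquad\text{or}\qquad\psi_\theta=\psi_\theta(0)+\int(1-1_{D_u})\,dm_\theta(u).
\]
Choose $A_{\theta,u}$ with $|A_{\theta,u}|=|D_u|$ and $\int_{A_{\theta,u}}F_\theta=\int_{D_u}F_\theta^*$. A measurable choice is a superlevel set of $F_\theta$, completed by the part of the level set nearest to $0$. Define $\tilde\Lambda$ like $\Lambda$, with $A_{\theta,u}$ in place of $D_u$. The left side of the claim is $\int F\tilde\Lambda$. By H\"older's inequality or its reverse, it suffices to show that
\[
\int\tilde\Lambda^qw\le\int\Lambda^qw .
\]

For $\beta>0$ the weight $w$ is a superposition of Gaussians, and hence of indicators of products of $d$ centred balls. For $\beta=0$ it is an increasing limit of such indicators. So let $w$ be one of them. By monotone or dominated convergence we may take $dm_\theta\,d\mu$ to be finite. By the law of large numbers and bounded convergence we may take it to be finitely supported.

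Now apply Theorem \ref{rearr} with $J=u_1\cdots u_dJ_0$. Here $J_0$ is the multiaffine polynomial that agrees at the vertices of the cube with
\[
\Big(\sum_{i>d}c_iu_i\Big)^q\qquad\text{or}\qquad\Big(\Lambda(0)+\sum_{i>d}c_i(1-u_i)\Big)^q,
\]
the $c_i>0$ being the masses. The mixed differences of order at most $d+1$ of these functions are nonnegative, since $q>d$ in the first case and $q<0$ in the second. The derivatives $\partial_IJ_0$ on the cube are averages of such differences, so the hypothesis holds.
\end{proof}

\section{Sharp inequalities for the cosine and sine transforms}

In this section $\nu,p,q,b$ are as in Theorem 2. We take $\F=\R$ if $\K=\R$ and $\F=\C$ otherwise, so that $b=\dim_\R\F$. Jensen's inequality gives $\int(\cR_{k,j}u)^q\le\int u^q$ for $u\ge0$. By \eqref{factor} it therefore suffices to treat $\cS=\cS^{(\nu)}_{n-r,r}$. We put $\cB(f,h)=\int h\,\cS f$ for $f,h\ge0$.

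\subsection{The sine kernel in graph coordinates}
Fix a unit vector $e$. Almost every $\xi\in G_{n,r}$ is a graph
\[
\xi=\{v+e\,s^*v:v\in\xi'\},\qquad \xi'\subset e^\perp,\quad s\in\xi'.
\]
For $u\perp e$, the map $1+eu^*$ acts by $s\mapsto s+P_{\xi'}u$. The Jacobian formula then gives $d\xi=\ang s^{-an}ds\,d\xi'$, with Lebesgue measure $ds$ suitably normalized. Let $(\zeta',t)$ be the same coordinates for $\zeta\in G_{n,n-r}$.

Generically $\xi'\cap\zeta'$ is a line. Let $v$ be a unit vector in it. Extend $v$ to orthonormal bases of $\xi'$ and of $\zeta'$, and lift these to $\xi$ and $\zeta$. The lifted bases span volumes $\ang s^a$ and $\ang t^a$, and their first vectors differ by $e\,(s-t)^*v$. Taking the determinant of all $n$ vectors gives
\begin{equation}\label{kernel}
|\Sin(\xi,\zeta)|=c(\xi',\zeta')\,\frac{|v^*(s-t)|}{\ang s\ang t},\qquad c(\xi',\zeta')>0 .
\end{equation}

Let $\ell_v(s)$ be the orthogonal projection of $v^*s$ onto $\F$. It is an $\F$-linear form on $\xi'\cong\F^{ar/b}$, and likewise on $\zeta'\cong\F^{a(n-r)/b}$. Since $2\nu>-b$, the average of $|\ell_v(s)|^{2\nu}$ over the unit vectors $v$ of a line is a constant times $|v^*s|^{2\nu}$. Put
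\[
F(\xi',s)=f(\xi)\ang s^{-an-2\nu},\qquad H(\zeta',t)=h(\zeta)\ang t^{-an-2\nu}.
\]
For $\theta=(\xi',\zeta',v)$, let $F_\theta$ and $H_\theta$ be the images of $F(\xi',\cdot)$ and $H(\zeta',\cdot)$ under $\ell_v$. With $K(z)=|z|^{2\nu}$, formula \eqref{kernel} gives
\begin{equation}\label{B}
\cB(f,h)=\int I(F_\theta,H_\theta)\,d\mu(\theta),\qquad I(\phi,\phi')=\int_\F\phi\,(K*\phi').
\end{equation}
The measure $\mu$ is invariant under the unitary group of $e^\perp$, and it has an almost everywhere positive density on the manifold of triples $\theta$. For $f=1$ the marginals $F_\theta$ are positive, symmetric decreasing and independent of $\theta$, and the same holds for $h=1$. As $\cB(1,1)=1$, the measure $\mu$ is finite.

Since $\dist(e,\xi)=\ang s^{-1}$, we have
\begin{equation}\label{moment}
\iint F\,\ang s^\tau\,ds\,d\xi'=\int f(\xi)\dist(e,\xi)^{2\nu-\tau}d\xi .
\end{equation}
If $f\in L^1$ and $\tau-2\nu<a(n-r)$, this is finite for almost every $e$. We call $e$ \emph{good} for $f$ if it is finite for $\tau=0$, and similarly for $h$. Almost every $e$ is good for an integrable function, and every $e$ is good for a bounded one.

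We use two classical facts about nonzero integrable functions $\phi,\phi'\ge0$ on $\F$ \cite[Theorems 3.4, 3.7, 3.9]{LL}.
\begin{itemize}
\item[(a)] Let $\psi\ge0$ be radial and strictly monotone in the same direction as $K$. Then $\int\phi\psi\preceq\int\phi^*\psi$, and finite equality forces $\phi=\phi^*$.
\item[(b)] We have $I(\phi,\phi')\preceq I(\phi^*,\phi'^*)$. Finite equality forces $\phi$ and $\phi'$ to be translates of $\phi^*$ and $\phi'^*$ by the same vector.
\end{itemize}
The increasing case follows from the decreasing one by truncation. For the equality statements one writes $K=(K+e^{-K})-e^{-K}$, and likewise for $\psi$. Note also that $K*\phi^*$, when finite, is strictly monotone in the same direction as $K$. Indeed it suffices to take for $\phi^*$ the indicator of a ball, and to reflect in the bisector of two points on a ray.

\subsection{The rearranged form}
Put $\cB^*(f,h)=\int I(F_\theta^*,H_\theta^*)\,d\mu$, so that $\cB\preceq\cB^*$. The rearranged marginals need not be the marginals of any function. We show that $\cB^*$ nevertheless has the same best constant as $\cB$. For $\eps>0$ let
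\[
\cB_\eps(f,h)=\cB(f,h)+\eps\,\cB(f,1)\,\cB(1,h),
\]
and define $\cB_\eps^*$ from $\cB^*$ in the same way. Take $q_1=q$ if $\nu>0$, and $an/b<q_1<q$ if $\nu<0$. Let $\frac1{p_1}+\frac1{q_1}=1$, and let $C_\eps$ be the best constant in $\cB_\eps(f,h)\preceq C_\eps\|f\|_{p_1}\|h\|_{p_1}$.

\begin{proposition}\label{key}
If $e$ is good for $f$ and $h$, then $\cB^*_\eps(f,h)\preceq C_\eps\|f\|_{p_1}\|h\|_{p_1}$.
\end{proposition}
\begin{proof}
By monotone convergence we may take $f,h$ bounded and nonzero. Let $\phi_0$ be the marginal belonging to the function $1$ on $G_{n,n-r}$, and put
\[
\psi_\theta=K*\big(H_\theta^*+\eps\,\cB^*(1,h)\phi_0\big).
\]
Write $d\mu=d\mu_{\xi'}\,d\xi'$, and define a function $u$ on $G_{n,r}$ by
\[
u(\xi)\ang s^{2\nu}=\int\psi_\theta(\ell_vs)\,d\mu_{\xi'}(\theta).
\]
The functions $\psi_\theta$ lie between two fixed positive multiples of $K*\phi_0$. Since $\cS^*1=1$, the function $u$ lies between two positive constants. For every bounded $f\ge0$,
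\[
\int fu=\iint F_\theta\psi_\theta\,dz\,d\mu,\qquad\cB_\eps^*(f,h)=\iint F_\theta^*\psi_\theta\,dz\,d\mu .
\]

Apply Corollary \ref{dual} on each $\xi'$, with exponent $q_1$ and $\beta=an+2\nu q_1\ge0$. This is allowed because $ar/b<an/b$. The two integrals on its right side, integrated over $\xi'$, are $\int f^{p_1}$ and $\int u^{q_1}$. H\"older's inequality in $\xi'$, or its reverse, gives
\begin{equation}\label{chain}
\int fu\preceq\cB_\eps^*(f,h)\preceq\|f\|_{p_1}\|u\|_{q_1}.
\end{equation}

Let $\tilde f$ be the multiple of $u^{q_1-1}$ with $\|\tilde f\|_{p_1}=1$. For $\tilde f$ the two ends of \eqref{chain} agree. By (a), $\tilde F_\theta=\tilde F_\theta^*$ for almost all $\theta$. Moreover $\cB^*_\eps(f,h)\preceq\|f\|_{p_1}\cB_\eps^*(\tilde f,h)$.

Now exchange the two Grassmannians, keeping $\tilde f$ fixed. We obtain $\tilde h$ with $\|\tilde h\|_{p_1}=1$ and $\tilde H_\theta=\tilde H_\theta^*$, such that $\cB_\eps^*(\tilde f,h)\preceq\|h\|_{p_1}\cB_\eps^*(\tilde f,\tilde h)$. Finally $\cB_\eps^*(\tilde f,\tilde h)=\cB_\eps(\tilde f,\tilde h)\preceq C_\eps$.
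\end{proof}

\begin{proof}[Proof of Theorem 2, (1) and (2)]
The constant $C_\eps$ is attained by integrable $f,h\ge0$ of norm one. For $\nu<0$ this follows from Proposition \ref{bounded} and Lemma \ref{compact}. For $\nu>0$ take a minimizing sequence. By the reverse H\"older inequality we may replace $f$ by the normalized multiple of $(\cS^*h+\eps\int h)^{q-1}$, and then replace $h$ in the same way. The functions $\eps+\cS^*h/\int h$ are equicontinuous and uniformly bounded above and below. So the Arzel\`a--Ascoli theorem gives a minimizer.

Let $e$ be good for this pair. Proposition \ref{key} forces $\cB_\eps^*(f,h)=\cB_\eps(f,h)$, and hence $\cB^*(f,1)=\cB(f,1)$. By (a), almost every $F_\theta$ is even. So for almost every $\xi'$ the Fourier transform of $F(\xi',\cdot)$ is even, and $F$ is even in $s$. This says that $f$ is invariant under $1-2ee^*$.

By Lemma \ref{refl}, $f$ is constant, and so is $h$. Thus $C_\eps=1+\eps$. Let $\eps\to0$ and $q_1\to q$ in Proposition \ref{key} for bounded functions, and then use monotone convergence. For good $e$ we get
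\begin{equation}\label{final}
\cB(f,h)\preceq\cB^*(f,h)\preceq\|f\|_p\|h\|_p .
\end{equation}
For bounded nonzero $f\ge0$, the choice $h=(\cS f)^{q-1}$ gives $\|\cS f\|_q\preceq\|f\|_p$. The general case follows by monotone convergence and $|\cS f|\le\cS|f|$.
\end{proof}

\subsection{Characterization of the extremal functions}
\begin{proof}[Proof of Theorem 2, (3)]
By \eqref{inter}, $\cS\delta_g^{-n/p}=\delta_g^{-n/q}$, so these functions give equality. The probability densities $\delta_g^{-n}$ tend to $0$ in measure as $g\to\infty$. Hence $\int\delta_g^{-n\tau}$ tends to $0$ for $0<\tau<1$ and to $\infty$ for $\tau>1$. This shows that neither exponent can be improved.

Conversely, let $f\ne0$ give equality. The kernel is positive almost everywhere, so $f$ has constant phase, and we take $f\ge0$. If $\nu>0$, then $\cS f$ is bounded on some set $E$ of positive measure. Since $\cS^*1_E$ is continuous and positive, $f\in L^1$ in this case too. With $h=(\cS f)^{q-1}$ we have equality throughout \eqref{final}. The equality case of H\"older's inequality makes $f$ a multiple of $(\cS^*h)^{q-1}$. So $f$ and $h$ are integrable and positive almost everywhere, and each determines the other. We may thus assume $2r\le n$.

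By (b), for almost every $e$ and $\theta$ the functions $F_\theta$ and $H_\theta$ are symmetric about a common point of $\F$. This point is a function of $(\xi',v)$ and also of $(\zeta',v)$. By Fubini's theorem it is a function $z(v)$ of $v$ alone.

\emph{The case $r\ge2$.} Here $1-2\nu<a(n-r)$. By \eqref{moment}, for almost every $e$ and $\xi'$ the function $F(\xi',\cdot)$ has a barycentre $m(\xi')$. Then $z(v)=\ell_v(m(\xi'))$, and $F(\xi',\cdot)$ is symmetric about $m(\xi')$.

Extend $\Re z$ to $e^\perp$ by positive homogeneity of degree one. It agrees almost everywhere with a real linear form on almost every $\xi'$. As $r\ge2$, it is additive on almost every pair of vectors. Being measurable, it equals $\Re v^*u$ almost everywhere, for some $u\perp e$. So $m(\xi')=P_{\xi'}u$.

The reflection $1-2ee^*+2eu^*$ along $e$ acts by $s\mapsto2P_{\xi'}u-s$. It therefore preserves $f^pd\xi=F^pds\,d\xi'$, and Lemma \ref{refl} finishes this case.

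\emph{The case $r=1$.} Again $F(\xi',\cdot)$ is symmetric about a point. This is immediate if $\K=\F$, and for $\K=\HH$ the barycentre argument applies because $1-2\nu<4$. Put
\[
\rho(x)=|x|^2f(x\K)^{-2p/(an)},
\]
so that $\rho(v+e\,s^*v)=F(v\K,s)^{-2p/(an)}$ for unit $v\perp e$. For almost every two-dimensional subspace $W$ and almost every $e\in W$, the restriction $\rho|_W$ is thus invariant under a reflection of $W$ along $e$. So is the finite measure $f^{2p/n}d\xi$ on the lines of $W$, whose density is $\rho^{-a}$. By Lemma \ref{refl} in dimension two, $\rho|_W$ is a Hermitian form.

It follows that $\rho(x+y)+\rho(x-y)=2\rho(x)+2\rho(y)$ for almost all $x,y$. In particular $\rho(x+y)\le2\rho(x)+2\rho(y)$, so $\rho$ is locally essentially bounded, by Steinhaus' theorem and homogeneity. Differentiating the identity once in $x$ and once in $y$ shows that the distributional Hessian of $\rho$ is constant. So $\rho$ is a quadratic form. It is invariant under unit scalars, and it is definite because $\int f^p<\infty$. Hence $\rho(x)=c|gx|^2$ with $g\in SL$, and $f$ is a multiple of $\delta_g^{-n/p}$.
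\end{proof}

\section{The Radon transform on $L^p$ spaces}

We fix $j<k$ and write $\cR=\cR_{k,j}$ and $l=n-k$.

\subsection{A preliminary bound}
We use the following case of \cite[Theorem 1]{Gre}. \emph{Let $L_X:\R^{d_1}\to\R^{d_2}$ be surjective linear maps depending smoothly on $X\in\R^{d_3}$. Let $1<p<\infty$ and $q=pd_1/d_2$. Suppose that
\begin{equation}\label{test}
\sup_\Omega\int\det(L_X\Omega L_X^T)^{-\frac1{2(p-1)}}\,dX<\infty,
\end{equation}
where $\Omega$ runs over the positive definite matrices of determinant one. Then the operator $TF(Y)=\int F(X,L_XY)\,dX$ is bounded from $L^p(\R^{d_3+d_2})$ to $L^q(\R^{d_1})$.}

\begin{lemma}\label{apriori}
The transform $\cR$ is bounded from $L^{n/k}$ to $L^{n/j}$.
\end{lemma}
\begin{proof}
Write $\eta$ as the graph of $Y\in M_{l,k}(\K)$. Write $\xi\subset\eta$ as the column space of $\binom{x}{Yx}$, where $x=\binom{I_j}{X}\in M_{k,j}(\K)$. Finitely many unitary translates of a compact part of this chart cover the flag manifold. So it suffices to verify \eqref{test} for $L_XY=Yx$ and $p=n/k$.

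Let $\vol(Q|E)$ be the factor by which a real linear map $Q$ multiplies volume on $E$. The invariant measure on $G_{k,j}$ is a multiple of $\detR(x^*x)^{-k/2}dX$. With $\Omega=Q^TQ$ acting on $(\K^k)^l$, the integral in \eqref{test} is therefore a multiple of
\[
\int_{G_{k,j}}\vol(Q|\xi^l)^{-k/l}\,d\xi .
\]
Choose $Q$ block triangular, with diagonal blocks $Q_1,\dots,Q_l$. Then $\vol(Q|\xi^l)\ge\prod\vol(Q_i|\xi)$. By H\"older's inequality it suffices to prove, for invertible real linear $Q$ on $\K^k$, that
\begin{equation}\label{block}
\int_{G_{k,j}}\vol(Q|\xi)^{-k}d\xi\le C|\detR Q|^{-j}.
\end{equation}

Polar coordinates on the space of $k\times j$ matrices $y$ give
\[
|\detR Q|^{-j}=c\int e^{-|Qy|^2}dy=c'\int_{G_{k,j}}\int_{\xi^j}e^{-|Qy|^2}|\detR y|^{k-j}dy\,d\xi,
\]
where $Q$ acts on each column. Put $w=\vol(Q|\xi)$. The inner integral is a constant times $w^{-j}\,\E|\detR y|^{k-j}$, where $y$ is a $j\times j$ matrix with independent, identically distributed Gaussian columns.

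Given the earlier rows, the entries of the row $y_i$ are independent. Their densities have a nonrandom maximum $m_i$, and $\prod m_i=cw$. We have $|\detR y|=\prod\lambda_i^a$, where $\lambda_i$ is the distance from $y_i$ to the span of the earlier rows. Let $u$ be a unit column vector killed by those rows. Then $\lambda_i\ge|y_iu|$, and $y_iu$ has conditional density at most $Cm_i$ on $\K$. So the conditional mean of $\lambda_i^{a(k-j)}$ is at least $cm_i^{j-k}$. Hence $\E|\detR y|^{k-j}\ge cw^{j-k}$, which proves \eqref{block}.
\end{proof}

\subsection{The second variation}
\begin{lemma}\label{rigid}
Let $f\in L^1(G_{n,j})$ be real, and suppose that for almost all $\eta$
\begin{equation}\label{iso}
\int_{\xi\subset\eta}f(\xi)P_\xi\,d_\eta\xi=\frac jk\,\cR f(\eta)P_\eta .
\end{equation}
Then $\cR f$ is constant.
\end{lemma}
\begin{proof}
Condition \eqref{iso} is linear and $G$-invariant. After convolution on $G$ we may assume that $f$ is smooth. Then \eqref{iso} also holds for the derivatives $Yf$, with $Y$ in the Lie algebra of $G$.

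Put $\mathcal Df=\sum(Yf)Y$, summed over an orthonormal basis. The skew-Hermitian matrix $\mathcal Df(\xi)$ is orthogonal to the isotropy algebra of $\xi$. So its diagonal blocks relative to $\xi\oplus\xi^\perp$ vanish. For $\xi\subset\eta$ this gives
\[
(1-P_\eta)\,\mathcal Df(\xi)\,(P_\eta-P_\xi)=0.
\]
Integrating over $\xi\subset\eta$ and using \eqref{iso} for each $Yf$, we obtain
\[
\Big(1-\frac jk\Big)(1-P_\eta)\,\mathcal D(\cR f)(\eta)\,P_\eta=0 .
\]
So the off-diagonal blocks of $\mathcal D(\cR f)(\eta)$ vanish as well, and $\cR f$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Put $c_1=k/n$ and $c_2=(n-j)/n$. For $0<t\le1$ let $1/p_i=tc_i$. Suppose that $f,h\ge0$ maximize $\int h\,\cR f$ subject to $\|f\|_{p_1}=\|h\|_{p_2}=1$. For $t<1$ such a pair exists, by Lemmas \ref{apriori} and \ref{compact}. The Euler--Lagrange equations say that $\cR f$ and $\cR^*h$ are multiples of $h^{p_2-1}$ and $f^{p_1-1}$. Let $\E$ be the expectation for the probability measure on flags with density proportional to $f(\xi)h(\eta)$. Its marginals are $f^{p_1}d\xi$ and $h^{p_2}d\eta$.

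For traceless Hermitian $X$ and $g=e^X$, put
\[
D_1=\delta_g(\xi)^{-n},\qquad D_2=\delta_g(\eta)^{-n},\qquad D_0=D_1^{c_1}D_2^{c_2}.
\]
These are the Jacobians of $g$ on $G_{n,j}$, on $G_{n,k}$ and on the flag manifold. Let $\nabla$ and $\Delta$ be the gradient and Laplacian in $X$ at $X=0$. Then
\[
\nabla D_1=-an\big(P_\xi-\tfrac jn\big),\qquad\nabla D_2=-an\big(P_\eta-\tfrac kn\big),\qquad\Delta D_i=0\quad(i=0,1,2).
\]
For the last identity, note that $\Delta D_i$ is a $G$-invariant function of the flag, hence constant, and that $D_i$ has integral $1$ for every $X$.

Let $\psi(\eta)$ be real and bounded. Compare $(f,h)$ with the pair $f\circ g^{-1}$, $((1+\eps\psi)h)\circ g^{-1}$. This shows that the smooth function
\[
\cG(X,\eps)=\frac1{p_1}\log\E D_1+\frac1{p_2}\log\E\big[(1+\eps\psi)^{p_2}D_2\big]-\log\E\big[(1+\eps\psi)D_0\big]
\]
has a minimum at $(0,0)$. Put $v_i=\E\nabla D_i$, so that $v_0=c_1v_1+c_2v_2$.

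We can arrange that $v_0=0$. If $t<1$, this is automatic, since $0=\nabla\cG=(t-1)v_0$. If $t=1$, then by \eqref{inter} the group $SL$ acts on the maximizers, pushing forward the measure on flags. By Lemma \ref{proper}, the function $\E[k\log\delta_g(\xi)+(n-j)\log\delta_g(\eta)]$ has a minimum on $SL$. We move this minimum to the identity, and then $v_0=0$.

Now, at $\eps=0$,
\[
0\le\Delta\cG=-\frac{|v_1|^2}{p_1}-\frac{|v_2|^2}{p_2}.
\]
So $v_1=v_2=0$, and the Hessian of $\cG$ in $X$ has trace zero. The full Hessian is positive semidefinite. Hence its $X$-block vanishes, and so do the mixed derivatives:
\[
0=\partial_\eps\nabla\cG=\E\big[\psi\,(\nabla D_2-\nabla D_0)\big]=a\,\E\big[\psi(\eta)(kP_\xi-jP_\eta)\big].
\]
This is \eqref{iso} where $h>0$. Where $h=0$ we have $\cR f=0$, and \eqref{iso} is trivial. By Lemma \ref{rigid} and the Euler--Lagrange equations, $h$ and $f$ are constant.

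The maximum is therefore $1$ for every $t<1$, and letting $t\to1$ proves \eqref{rubin}. The case $t=1$, together with \eqref{inter}, shows that the nonnegative extremals are the multiples of $\pi_{n/k}(g)1=\delta_g^{-k}$. For a complex extremal we may thus assume $|f|=1$. Then $|\cR f|=1$, and $f$ is constant because the eigenvalue \eqref{RR} is less than $1$ for $\m\ne0$.

The points $(1/p,1/q)$ satisfying \eqref{region} form the convex hull of $(0,0)$, $(0,1)$, $(1,1)$ and $(k/n,j/n)$. The norm is $1$ at these four points, and hence throughout by interpolation. Conversely, let $f$ be the indicator of $\{\xi:|P_\xi e|<\eps\}$, a set of measure comparable to $\eps^{aj}$. Then $\cR f=1$ on $\{\eta:|P_\eta e|<\eps\}$, a set of measure comparable to $\eps^{ak}$. This forces the first condition in \eqref{region}. The second is the first applied to $\cR^*$, which becomes $\cR_{n-j,n-k}$ under orthogonal complements.
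\end{proof}

\subsection{Quaternionic projective spaces}
The same variation completes the range of Theorem 2(1) in rank one.

\begin{proposition}\label{quat}
Let $\K=\HH$ and $-2<\nu\le-1$, with $p,q$ as in \eqref{pq}. Then $\|\cC^{(\nu)}_{1,1}f\|_q\le\|f\|_p$.
\end{proposition}
\begin{proof}
Let $p_1>p$. By Proposition \ref{bounded} and Lemma \ref{compact}, the form $\int h\,\cS^{(\nu)}_{n-1,1}f$ attains its maximum $C$ over $\|f\|_{p_1}=\|h\|_{p_1}=1$ at some $f,h\ge0$. Let $\E$ refer to the density proportional to $f(\xi)h(\zeta)|\Sin(\xi,\zeta)|^{2\nu}$. Let $D_1,D_2$ be the Jacobians at $\xi$ and $\zeta$, and put $D_0=(D_1D_2)^{1/p}$.

As above, $p_1^{-1}\log(\E D_1\,\E D_2)-\log\E D_0$ has a minimum at $X=0$. Its gradient gives $\E\nabla D_0=0$, and its Laplacian then gives $\E\Delta D_0\le0$. We compute
\[
\Delta D_0=\frac{|\nabla D_1+\nabla D_2|^2}{p^2}-\frac{|\nabla D_1|^2+|\nabla D_2|^2}p
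=2\Big(\frac{4n}p\Big)^2\Big(\frac{\nu+2}{\nu+2n}-|\Sin(\xi,\zeta)|^2\Big).
\]
By \eqref{Nnu}, $(\nu+2)/(\nu+2n)=N_{\nu+1}/N_\nu$. Thus $\E|\Sin|^2\ge N_{\nu+1}/N_\nu$, which says that
\[
C\le\int h\,\cS^{(\nu+1)}_{n-1,1}f .
\]
The right side is at most $1$, by Theorem 2(1) and H\"older's inequality (trivially if $\nu=-1$). Let $p_1\to p$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{APPS} R. Adamczak, G. Paouris, P. Pivovarov and P. Simanjuntak, \emph{From intersection bodies to dual centroid bodies: a stochastic approach to isoperimetry}, arXiv:2211.16263.
\bibitem{AB} S. Alesker and J. Bernstein, \emph{Range characterization of the cosine transform on higher Grassmannians}, Adv. Math. 184 (2004).
\bibitem{AGS} S. Alesker, D. Gourevitch and S. Sahi, \emph{On an analytic description of the $\alpha$-cosine transform on real Grassmannians}, arXiv:1409.4882.
\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. 196 (2006).
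\bibitem{BC} K. Bezdek and R. Connelly, \emph{Pushing disks apart---the Kneser--Poulsen conjecture in the plane}, J. Reine Angew. Math. 553 (2002).
\bibitem{BLL} H. J. Brascamp, E. H. Lieb and J. M. Luttinger, \emph{A general rearrangement inequality for multiple integrals}, J. Funct. Anal. 17 (1974).
\bibitem{Ch} M. Christ, \emph{Extremizers of a Radon transform inequality}, in Advances in Analysis, Princeton Univ. Press, 2014.
\bibitem{CO} A. Cross and G. \'Olafsson, \emph{Partial cosine-Funk transforms at poles of the $\mathrm{Cos}^\lambda$ transform on Grassmann manifolds}, arXiv:1411.4089.
\bibitem{Dro} A. Drouot, \emph{Sharp constant for a $k$-plane transform inequality}, Anal. PDE 7 (2014).
\bibitem{Dru} S. W. Drury, \emph{A survey of $k$-plane transform estimates}, Contemp. Math. 91 (1989).
\bibitem{Ek} I. Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. 47 (1974).
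\bibitem{Fl} T. C. Flock, \emph{Uniqueness of extremizers for an endpoint inequality of the $k$-plane transform}, J. Geom. Anal. 26 (2016).
\bibitem{FL} R. L. Frank and E. H. Lieb, \emph{Sharp constants in several inequalities on the Heisenberg group}, Ann. of Math. 176 (2012).
\bibitem{GPSY} J. G\'omez-Serrano, J. Park, J. Shi and Y. Yao, \emph{Symmetry in stationary and uniformly rotating solutions of active scalar equations}, Duke Math. J. 170 (2021).
\bibitem{Gre} P. T. Gressman, \emph{Testing conditions for multilinear Radon--Brascamp--Lieb inequalities}, arXiv:2201.12201.
\bibitem{Gri} E. L. Grinberg, \emph{Radon transforms on higher rank Grassmannians}, J. Differential Geom. 24 (1986).
\bibitem{HY} F. Hang and P. C. Yang, \emph{A simpler proof of Frank and Lieb's sharp inequality on the Heisenberg group}, preprint, 2022.
\bibitem{IG} A. Ibiapina, C. Gomes, A. Pio, S. Belo and E. Ferreira, \emph{An orthogonality inequality in $\mathbb{RP}^{n-1}$ and the double-cap conjecture}, arXiv:2610.27523.
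\bibitem{Li} E. H. Lieb, \emph{Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}, Ann. of Math. 118 (1983).
\bibitem{LL} E. H. Lieb and M. Loss, \emph{Analysis}, 2nd ed., Amer. Math. Soc., 2001.
\bibitem{LZ} E. Lutwak and Gaoyong Zhang, \emph{Blaschke--Santal\'o inequalities}, J. Differential Geom. 47 (1997).
\bibitem{MY} E. Milman and A. Yehudayoff, \emph{Sharp isoperimetric inequalities for affine quermassintegrals}, J. Amer. Math. Soc. 36 (2023).
\bibitem{OP} G. \'Olafsson and A. Pasquale, \emph{The $\mathrm{Cos}^\lambda$ and $\mathrm{Sin}^\lambda$ transforms as intertwining operators between generalized principal series representations of $SL(n+1,\K)$}, arXiv:1103.4557.
\bibitem{Ru} B. Rubin, \emph{Norm estimates for $k$-plane transforms and geometric inequalities}, arXiv:1801.00186.
\bibitem{SZ} S. Sahi and Genkai Zhang, \emph{The Capelli identity and Radon transform for Grassmannians}, arXiv:1511.04966.
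\bibitem{Z} Genkai Zhang, \emph{Radon, cosine and sine transforms on Grassmannian manifolds}, Int. Math. Res. Not. (2009), arXiv:0810.5257.
\end{thebibliography}
\end{document}
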